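\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\title{Convex polygons have bounded Heesch numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\def\eps{\varepsilon}
\def\cT{\mathcal{T}}
\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\def\cB{\mathcal{B}}
\def\cE{\mathcal{E}}

\begin{document}
\maketitle

\begin{abstract}
We prove that there is an absolute constant $N_0$ such that a convex polygon tiles the plane as soon as it can be surrounded by $N_0$ layers of congruent copies.
This solves Heesch's problem for convex tiles.
It follows that Rao's list of 15 families contains not only every convex pentagon which tiles the plane, but every convex pentagon which can be surrounded $N_0$ times.
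\end{abstract}

\section{Introduction}

The convex polygons which tile the plane by congruent copies, mirror images allowed, have been classified. They are the triangles, the quadrilaterals, 15 families of pentagons and 3 families of hexagons \cite{Reinhardt,Niven,MMV,Rao}. The last step was Rao's computer-assisted proof that the list of pentagons is complete \cite{Rao}. The classification does not say how far an attempt to tile with a polygon outside the list can go. This is measured by the \emph{Heesch number}, the largest number of layers of copies which can be placed around a shape. Heesch's problem asks whether the finite Heesch numbers are bounded.

Heesch found a convex pentagon with Heesch number 1 in 1968 \cite{Heesch}. Other convex examples with this value are due to Agaoka \cite{Agaoka}, Kaplan \cite{Kaplan} and Sugimoto \cite{Sugimoto}. Mann conjectured that a convex polygon with at least seven sides cannot be surrounded twice; the recent note \cite{Dzuklevski} reports no progress on this conjecture. To our knowledge, no uniform bound was known even for convex pentagons. For arbitrary plane shapes the problem is open, and the record is 6 \cite{Basic6}. In 2026, finite Heesch numbers were shown to be unbounded for convex tiles of the hyperbolic plane \cite{Maiti} and for non-convex tiles of $\mathbb{R}^3$ \cite{Basic3}. They are also unbounded for finite sets of convex tiles of the plane \cite{Dzuklevski}.

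We show that a single convex tile of the Euclidean plane behaves in the opposite way.

\begin{theorem}\label{th:main}
There is an integer $N_0$ such that every plane convex body which can be surrounded $N_0$ times tiles the plane.
\end{theorem}

The constant depends neither on the shape nor on the number of sides, and the layers need not be edge-to-edge. Thus the hypothesis of Rao's theorem can be weakened from a tiling of the plane to a fixed number of layers (Corollary~\ref{cor:main}). The proof of Theorem~\ref{th:main} uses neither a computer nor the classification. It goes through an ultraproduct, and gives no numerical value for $N_0$.

The difficulty comes from very thin polygons. Such a tile can have arbitrarily many neighbors, and many layers of tiles need not cover a large disk, so the usual density arguments fail. The main idea is to follow stacks of almost parallel tiles. A neighboring stack can be much more populous only if it stands on sides of a steeper slope, and convexity limits the number of times this can happen.

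Section~\ref{sec:limit} builds a limit of counterexamples, and reduces the theorem to finding a \emph{tame} component in this limit. Section~\ref{sec:rich} constructs a set of tiles which is rich in stacks. Section~\ref{sec:tame} shows that almost every tile of this set has a tame component.

\section{Limit patches}\label{sec:limit}

A \emph{convex body} is a compact convex subset of $\mathbb{R}^2$ with non-empty interior. An \emph{$N$-patch} by a convex body is a sequence $\cT_0\subset\dots\subset\cT_N$ of finite sets of congruent copies of it such that:
\begin{itemize}
\item $\cT_0$ has one element, the \emph{central tile},
\item the elements of $\cT_N$ have pairwise disjoint interiors,
\item for $j<N$, the union of $\cT_j$ lies in the interior of the union of $\cT_{j+1}$.
\end{itemize}
The body \emph{can be surrounded $N$ times} if it has an $N$-patch. Holes are allowed, so Theorem~\ref{th:main} also holds for the definitions which forbid them.

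Two tiles of a patch which touch meet in a point or in a segment. Hence a convex body with a $1$-patch is a polygon. A tile which touches a tile of $\cT_j$, $j<N$, belongs to $\cT_{j+1}$. We will use the Extension Theorem \cite[Theorem 3.8.1]{GS}: if arbitrarily large disks can be covered by copies of a convex body with pairwise disjoint interiors, then this body tiles the plane.

\paragraph{The ultraproduct.}
Assume that Theorem~\ref{th:main} is false. For every $k$, choose a convex polygon $P_k$ of diameter $1$ which does not tile the plane, and a $k$-patch by $P_k$. Their ultraproduct along a non-principal ultrafilter on $\mathbb{N}$ is an internal convex polygon $P$, with an internal $N$-patch for an unlimited integer $N$. The number $n$ of sides of $P$ may be unlimited. Let $\ell_1,\dots,\ell_n$ be the lengths of the sides, and $\alpha_1,\dots,\alpha_n$ the angles.

We use the basic language of nonstandard analysis \cite{Goldblatt}. Elementary geometry applies to the patch by transfer. We write $x=O(y)$ if $x/y$ is limited, and $x\gg y$ if $x/y$ is unlimited. The words \emph{finite}, \emph{infinite} and \emph{countable} keep their ordinary meaning.

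An internal probability measure induces a countably additive measure, its \emph{Loeb measure} \cite{Loeb}, on a $\sigma$-algebra containing the internal measurable sets. A set of positive Loeb measure contains an internal set of positive Loeb measure. We use this for the normalized counting measure on an internal set of tiles, and once for the length on a unit segment.

From now on, a \emph{tile} is an element of $\cT_N$. For each tile $T$ we choose, internally, an isometry $h_T$ with $h_T(P)=T$. It labels the sides and corners of $T$. A tile is \emph{deep} if it lies in some $\cT_j$ with $N-j$ unlimited. A deep tile is completely surrounded, and the tiles which touch it are deep.

\paragraph{Axes and slopes.}
Fix a segment of length $1$ in $P$. We call it the \emph{axis}, and its endpoints the \emph{tips}. Let $\eps$ be the width of $P$ in the direction perpendicular to the axis. The orthogonal projection of $P$ on the line of the axis is the axis itself, so $P$ lies in a $1\times\eps$ rectangle and has area at least $\eps/2$.

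Every tile $T$ inherits an axis through $h_T$. Let $\angle(A,B)\in[0,\pi/2]$ be the angle between the axes of the tiles $A$ and $B$. The \emph{slope} $\theta_i\in[0,\pi/2]$ of the $i$th side is its angle with the axis. Since $\sum_i\ell_i\sin\theta_i=2\eps$, we have
\begin{equation}\label{eq:slopes}
\sum_i \ell_i\theta_i\le\pi\eps .
\end{equation}

\begin{proposition}\label{prop:basic}
\begin{enumerate}[(a)]
\item The sides of slope at least $\theta>0$ have total length at most $\pi\eps/\theta$, and each of their points is within $\pi\eps/\theta$ of a tip.
\item For $L\ge1$, the number of tiles $B$ which touch a given tile $A$ with $\angle(A,B)\le L\eps$ is $O(L)$.
\end{enumerate}
\end{proposition}
\begin{proof}
The bound on the length follows from (\ref{eq:slopes}). Let $q$ lie on a side of slope at least $\theta$. The line of this side meets the line of the axis at a point $z$ with $|q-z|\le\eps/\sin\theta$. As it supports $P$, the point $z$ is not strictly between the tips. So a tip lies between $z$ and the projection of $q$, which proves (a). The tiles in (b) lie in a rectangle of area $O(L\eps)$.
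\end{proof}

\paragraph{Links and components.}
The next definitions are adapted from the full and half vertices and the special faces of \cite{Rao}. Passing to a component which may be bounded by whole lines is also an idea of \cite[Lemma 2]{Rao}.

Let $v$ be a corner of a deep tile. Either every tile containing $v$ has a corner there, and $v$ is \emph{full}, or exactly one tile has $v$ in the relative interior of a side, and $v$ is \emph{half}. An \emph{end} at $v$ is a tile together with one of its sides having $v$ as an endpoint. It determines a ray from $v$. We link each end at $v$ to exactly one other end at $v$:
\begin{itemize}
\item two ends which determine the same ray form a \emph{folded link},
\item if $v$ is half, the two remaining ends determine opposite rays, and form a \emph{straight link}.
\end{itemize}
The two tiles lie on opposite sides of the line of the link if it is folded, and on the same side if it is straight.

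The \emph{component} $\Gamma(T)$ of a deep tile $T$ is the set of tiles reached from $T$ by finitely many links. A \emph{cusp} of $\Gamma(T)$ is a point which is a corner of infinitely many of its tiles. If a corner $v$ of a tile of $\Gamma(T)$ is not a cusp, then all the tiles with a corner at $v$ are in $\Gamma(T)$, as one sees by turning around $v$. We say that $\Gamma(T)$ is \emph{tame} if:
\begin{enumerate}[(T1)]
\item no tile of $\Gamma(T)$ shares a segment with infinitely many tiles of $\Gamma(T)$,
\item $\Gamma(T)$ has at most one cusp.
\end{enumerate}

\begin{lemma}\label{lem:real}
If $n$ is finite and some deep tile has a tame component, then some $P_k$ tiles the plane.
\end{lemma}
\begin{proof}
Let $\Gamma=\Gamma(T)$ be tame. It is countable. Let $v_0$ be its cusp, or any corner of $T$ if there is no cusp.

\emph{Rows.} A \emph{row} is a maximal sequence of sides of tiles of $\Gamma$ joined by straight links, indexed by an interval of $\mathbb{Z}$. Its sides follow each other on a line, and its tiles are on one side of this line. At an extremity, a row has a folded link to an extremity of another row, which starts in the same direction and has its tiles on the other side.

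Let $R$ be a finite row from $a$ to $b$, and let $R'$ be the row linked to it at $a$. We claim that $R'$ also ends at $b$, and is linked to $R$ there. If $R'$ reaches $b$, then one of its sides overlaps the side linked to $R$ at $b$. The two tiles lie on the same side of the line, so they are equal, and the claim holds. Suppose that $R'$ does not reach $b$. Then $R'$ is finite by (T1), and it ends at a point $c$ strictly between $a$ and $b$. The same argument, with $R$ and $R'$ exchanged, shows that $R$ ends at $c$, which is absurd.

So the finite rows come in pairs with the same extremities. Consequently, the rows with exactly one extremity also come in pairs.

\emph{A real copy of $\Gamma$.} Use complex coordinates in which $T$ has a corner at $0$ and a horizontal side. Let $\omega_j=\exp(\sqrt{-1}\,\alpha_j)$, and let $\mathfrak{A}$ be the ring generated by the $\ell_j$ and the $\omega_j^{\pm1}$. By induction along the links, every side in $\Gamma$ has a direction of the form $\pm\prod_j\omega_j^{m_j}$ with $m_j\in\mathbb{Z}$, and every corner is in $\mathfrak{A}$.

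By Hilbert's basis theorem, the integer polynomial relations between the $\ell_j$ and the $\omega_j^{\pm1}$ follow from finitely many of them. The integer linear relations between $\alpha_1,\dots,\alpha_n,\pi$ form a finitely generated group. By \L o\'s's theorem, there is therefore a $k$ such that $Q=P_k$ has $n$ sides and satisfies all the relations of both kinds.

Substituting the lengths and angles of $Q$ gives a ring homomorphism $\sigma:\mathfrak{A}\to\mathbb{C}$. It sends the corners of each $A\in\Gamma$ to the corners of a copy $\sigma(A)$ of $Q$. Folded and straight links keep their geometric form. At a corner which is not a cusp, the angles still add up to $2\pi$ if it is full, and to $\pi$ if it is half. Two paired rows are sent onto the same segment or the same ray, and a row without extremity is sent onto a whole line.

\emph{A flat surface.} Take two copies of the disjoint union of the polygons $\sigma(A)$, $A\in\Gamma$. In each copy, join the consecutive sides of each row at their common endpoint, and glue paired rows together. Glue each row without extremity to the same row in the other copy. In all cases we identify points with the same position in $\mathbb{C}$. The resulting space $\Sigma$ thus has a position map $\delta:\Sigma\to\mathbb{C}$. The function $f=|\delta-\sigma(v_0)|$ is $1$-Lipschitz along paths, and vanishes at the cusp.

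Call a subset of $\Sigma$ \emph{safe} if, for each $c>0$, its points with $f\ge c$ are centers of Euclidean disks in $\Sigma$ of a common positive radius. The polygon $Q$ coincides with a sector of a fixed radius near each corner. Except at the cusp, these sectors form a disk at a full corner, and a half-disk bounded by a row at a half corner. So the set of full corners is safe.

Fix $s>0$, and consider a point of a row with $f\ge c$, at distance at least $s$ from the extremities. Either it is close to a half corner of this row which is not the cusp, or it is bounded away from the corners of its polygon. In both cases the row bounds a half-disk around it, with a radius depending only on $Q$, $s$ and $c$. The same holds for the row glued to it. So the points of rows at distance at least $s$ from the extremities form a safe set. For small $s$ this set contains the half corners, and thus the set of all corners is safe. Since the extremities of rows are corners, the union of all the sides is safe, and hence so is $\Sigma$.

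Therefore $\{f>0\}$ is a flat surface without boundary, in which a geodesic can be extended as long as $f$ stays bounded away from $0$.

\emph{Unfolding.} The function $f$ is unbounded. This is clear if there is an infinite row. Otherwise $\delta$ is a local isometry on $\{f>0\}$, and a geodesic whose image moves radially away from $\sigma(v_0)$ can be extended forever.

Given $r>2$, take $x\in\Sigma$ with $f(x)>r+1$. The exponential map at $x$ is defined on the Euclidean disk of radius $r$, and is a local isometry since the surface is flat. As $Q$ is convex and has diameter $1$, every point of the concentric disk of radius $r-2$ lies in an isometric lift of a polygon of $\Sigma$. Two lifts whose interiors meet are lifts of the same polygon and agree on an open set, so they coincide. Hence non-overlapping copies of $Q$ cover a disk of radius $r-2$. The Extension Theorem applies.
\end{proof}

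If $\eps$ is not infinitesimal, then every tile touches finitely many tiles, by Proposition~\ref{prop:basic}(b). So the component of every deep tile is tame. Moreover $n$ is finite, because distinct sides of a deep tile share segments with distinct tiles. Lemma~\ref{lem:real} then contradicts the choice of the $P_k$. \emph{We may thus assume that $\eps$ is infinitesimal.}

\section{Construction of a rich set}\label{sec:rich}

Two tiles at limited distance are \emph{aligned} if one of them lies within $O(\eps)$ of the line of the axis of the other. This is an equivalence relation. Aligned tiles make an angle $O(\eps)$. Conversely, two tiles at distance $O(\eps)$ which make an angle $O(\eps)$ are aligned.

Let $d>0$ with $\eps=O(d)$. A \emph{$d$-stack} is a sequence $(T_i)_{i\in\mathbb{N}}$ of distinct aligned deep tiles such that each isometry $g_i=h_{T_i}h_{T_0}^{-1}$:
\begin{itemize}
\item preserves the orientation, and has rotation angle $O(\eps)$,
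\item moves every point of $T_0$ by a distance which is $O(d)$ and has standard part at most $10^{-3}$.
\end{itemize}
The implied constants may depend on $i$. We call the $g_i$ the \emph{motions} of the stack. Because of the first condition, the second one extends to all points at limited distance from $T_0$. By the pigeonhole principle, any infinite set of aligned deep tiles in a disk of limited radius contains a $1$-stack.

A non-empty internal set $F$ of deep tiles is \emph{$d$-rich} if each of its subsets of positive Loeb measure contains a $d$-stack. The goal of this section is the following lemma.

\begin{lemma}\label{lem:rich}
There is a $d$ with the two following properties.
\begin{enumerate}[(a)]
\item There is a $d$-rich set.
\item Let $(A_i)$ be a $d$-stack with motions $g_i$. If $(B_i)$ is a sequence of tiles such that $B_0$ touches $A_0$ and $h_{B_i}=g_ih_{B_0}$ for all $i$, then $(B_i)$ is a $d$-stack.
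\end{enumerate}
\end{lemma}

\paragraph{Middle points and exits.}
A \emph{middle point} of a tile is a point of this tile at distance at least $1/5$ from both tips.

\begin{proposition}\label{prop:middle}
If $a$ and $b$ are middle points of tiles $A$ and $B$, then $\angle(A,B)\le10(|a-b|+2\eps)$. There is a standard constant $K$ such that, for $\eps\le w\le1$, at most $Kw/\eps$ tiles have a middle point in a given internal set of diameter at most $w$.
\end{proposition}
\begin{proof}
The projections of $a$ and $b$ on the respective axes are at distance at most $s=|a-b|+2\eps$ from each other, and more than $1/6$ from the tips. If $\sin\angle(A,B)>6s$, then the two axes cross at a point interior to both. Around this point each tile contains a half-disk bounded by its axis, and these half-disks overlap, which is impossible. So $\angle(A,B)\le3\pi s$. The tiles of the second statement therefore lie in a rectangle of length $O(1)$ and width $O(w)$, with absolute constants.
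\end{proof}

Given a \emph{center} $o$, let $\cC$ be the circle of radius $1/4$ and $\cD$ the closed disk of radius $1/100$ around $o$. An \emph{exit} of a tile is a middle point on $\cC$. If a tile contains a point $q\in\cD$ and a point $t$ with $|t-q|\ge0.49$, then the segment $qt$ crosses $\cC$ at an exit. One of the tips is at distance at least $1/2$ from $q$, so every tile meeting $\cD$ has an exit in its interior.

A \emph{place} is a class of points of $\cC$ for the relation $|a-b|=O(\eps)$. By Proposition~\ref{prop:middle}, tiles with exits in the same place are aligned, and only finitely many tiles have an exit on a given arc of length $O(\eps)$.

Let $A,B,A',B'$ be tiles with exits $a,b,a',b'$, and let $p\in A\cap B\cap\cD$ and $p'\in A'\cap B'\cap\cD$. The associated \emph{fence} is the closed curve made of the broken line $apb$, the shorter arc $bb'$ of $\cC$, the broken line $b'p'a'$ and the shorter arc $a'a$. It need not be simple. A point off the fence is \emph{enclosed} if its winding number is odd.

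\begin{proposition}\label{prop:fence}
If a tile $X\notin\{A,B,A',B'\}$ contains an enclosed point, then all its exits are on the arcs $aa'$ and $bb'$.
\end{proposition}
\begin{proof}
The enclosed points form an open set inside $\cC$. The part of the interior of $X$ inside $\cC$ is convex and misses the fence, so it is entirely enclosed. Every exit of $X$ is in its closure. But the winding number vanishes near any point of $\cC$ outside the two arcs.
\end{proof}

\paragraph{Heavy slopes.}
For $0<\psi\le\pi/2$, let $\lambda(\psi)$ be the total length of the sides of $P$ with slope in $[\psi/2,2\psi]$. By Proposition~\ref{prop:basic}(a), $\psi\lambda(\psi)\le2\pi\eps$. We say that $\psi$ is \emph{heavy} if
$$\psi\lambda(\psi)\ge\frac{\eps}{16K}.$$
These sides then contribute at least $\eps/(32K)$ to (\ref{eq:slopes}). So a sequence of heavy slopes, each more than four times the previous one, has at most $32\pi K$ terms.

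The next proposition says that the gap between two parallel tiles standing far apart on a common floor contains a rich set.

\begin{proposition}\label{prop:gap}
Let $A,B,A',B'$ be deep tiles, where $A=A'$ is allowed. Let $p\in A\cap B$ and $p'\in A'\cap B'$, with $x=|p-p'|\le1/500$. Suppose that, for the center $p$, the four tiles have exits $a,b,a',b'$ such that:
\begin{itemize}
\item $|a-a'|=O(\eps)$ and $|b-b'|\gg\eps$,
\item the angle between the vectors $b-p$ and $b'-p'$ is $O(\eps)$.
\end{itemize}
Let $\psi=\angle(A,B)$. Then $x\psi\gg\eps$, the slope $\psi$ is heavy, and there is an $(\eps/\psi)$-rich set.
\end{proposition}
\begin{proof}
Let $\Delta$ be the line of the axis of $A$, let $e=b-p$, and let $w$ be the distance from $p'$ to the line $pb$. The tiles $B$ and $B'$ lie within $O(\eps)$ of the lines of direction $e$ through $p$ and $p'$ respectively. The arc $bb'$ has length at most $\frac{\pi}{2}w+O(\eps)$. So $w\gg\eps$, and this length is at most $2w$. The tiles $A$ and $A'$ are aligned, so $p$ and $p'$ are within $O(\eps)$ of $\Delta$, and $w=x\sin\psi+O(\eps)$. Hence
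$$x\psi\gg\eps,\qquad \psi\gg\eps,\qquad w\le\psi/250 .$$

\emph{The floor.} Call \emph{floor tiles} the deep tiles with an exit on the arc $aa'$. There are finitely many of them, they include $A$ and $A'$, and they lie within $O(\eps)$ of $\Delta$.

Let $M$ be a line of direction $e$ which meets the middle third of the segment $pp'$ and contains no corner of a tile. It strictly separates $B$ from $B'$, and crosses the arc $bb'$ once. Its points within $O(\eps)$ of $\Delta$ are within $O(\eps/\psi)$ of the segment $pp'$, so they are in $\cD$. The part $paa'p'$ of the fence joins the two sides of $M$ and stays within $O(\eps)$ of $\Delta$. Thus $M$ meets this part, and only at points of $(A\cup A')\cap\cD$.

Follow $M$ from the arc $bb'$ in the direction $-e$, until the first point $q$ of a floor tile. Then $q\in\cD$, and the points passed on the way are enclosed. Since floor tiles are deep, the points just before $q$ belong to a deep tile $X$, which shares a segment around $q$ with a floor tile. The tile $X$ is not $B$, $B'$ or a floor tile. By Proposition~\ref{prop:fence}, its exits are on the arc $bb'$. By Proposition~\ref{prop:middle},
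\begin{equation}\label{eq:XB}
\angle(X,B)\le21w\le\psi/10 .
\end{equation}

\emph{Counting.} As $M$ varies, the points $q$ form an internal union of segments, whose orthogonal projection on $e^\perp$ has length $w/3$. A side of a floor tile, of length $\ell$ and at an angle $\theta\ge\psi/10$ with $\Delta$, has a projection of length at most $\ell(\theta+2\psi)\le21\ell\theta$. The sum of $\ell\theta$ over all sides of floor tiles is $O(\eps)$, since these are finitely many convex polygons in a strip of width $O(\eps)$ around $\Delta$. Discard the points $q$ on the sides with $\theta\ge\psi/10$. The remaining set $S$ has a projection of length at least $w/4$. Its segments make an angle at most $2\psi$ with $e$, so $S$ has length at least $w/(8\psi)$.

Let $F$ be the internal set of the tiles $X$ obtained from the points of $S$. By (\ref{eq:XB}), each segment of $S$ on such a tile lies on a side of slope in $[\psi/2,2\psi]$. So $|F|\lambda(\psi)\ge w/(8\psi)$. Since $|F|\le2Kw/\eps$ by Proposition~\ref{prop:middle}, the slope $\psi$ is heavy. Since $\psi\lambda(\psi)\le2\pi\eps$, we also have
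\begin{equation}\label{eq:F}
|F|\ge\frac{w}{16\pi\eps}.
\end{equation}

\emph{Richness.} For each $X\in F$, choose internally an exit $c_X$, and a point $q_X\in S$ from which $X$ is obtained. Let $U\subseteq F$ be internal, of positive measure. We claim that some place contains $c_X$ for infinitely many $X\in U$. If not, by countable additivity, there are a standard $\kappa$ and an internal $U'\subseteq U$ of positive measure such that each place contains $c_X$ for at most $\kappa$ tiles $X\in U'$. Cutting the arc $bb'$ into pieces of length at most $m\eps$ gives $|U'|\le\kappa(2w/(m\eps)+1)$ for every standard $m\ge1$. By (\ref{eq:F}), $U'$ has measure zero, a contradiction.

The infinitely many tiles given by the claim are aligned. Their points $q_X$ are within $O(\eps)$ of $\Delta$ and of the line of the axis of one of them. These two lines make an angle at least $\psi/2$, so the $q_X$ are at mutual distance $O(\eps/\psi)$. By Proposition~\ref{prop:basic}(a), each $X$ has a tip within $O(\eps/\psi)$ of $q_X$. Keep infinitely many tiles for which this is the same tip of $P$, and for which the $h_X$ have the same orientation. These tips are infinitely close to each other, and so are the exits $c_X$, so the axes point the same way. The motions between these tiles therefore have rotation angle $O(\eps)$, and move their points by $O(\eps/\psi)$, which is infinitesimal. Hence $U$ contains an $(\eps/\psi)$-stack.
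\end{proof}

\paragraph{A first rich set.}
We need one rich set to start from. The second case below uses the classical way of obtaining F\o lner sets from polynomial growth.

\begin{proposition}\label{prop:start}
There is a $d$-rich set for some $d$.
\end{proposition}
\begin{proof}
For a tile $A$ and an integer $L\ge1$, let $\mu(A,L)$ be the total length of the segments which $A$ shares with tiles $B$ such that $\angle(A,B)\ge L\eps$.

\emph{Case 1: $\mu(A,L)$ is not infinitesimal for some deep $A$ and some unlimited $L$.}
Discard the segments on the sides of $A$ of slope at least $c\eps$. For a large standard $c$, the remaining length is still not infinitesimal, by Proposition~\ref{prop:basic}(a). In the neighbor $B$, a remaining segment lies on a side of slope at least $(L-c)\eps$. These sides of $P$ have infinitesimal total length. So one of them, say $s$, is used by an unlimited number of neighbors.

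Choose a point $p_B$ in the segment shared with each of these neighbors. After a finite partition, we keep an unlimited number of them such that the $p_B$ are within $1/500$ of each other, the $h_B$ have the same orientation, and the outer normals of $A$ along the shared segments differ by angles at most $2c\eps$. The linear parts of the $h_B$ then differ by rotations of angle $O(\eps)$. The side $s$ is infinitely close to a tip of $P$. Let $t$ be the other tip. The directions of the vectors $h_B(t)-p_B$ agree up to $O(\eps)$.

Take one of the $p_B$ as the center, and take the exits on the segments from the $p_B$ to the $h_B(t)$. By Proposition~\ref{prop:middle}, this internal set of exits has diameter $\gg\eps$. So Proposition~\ref{prop:gap} applies, with $A'=A$ and $a'=a$.

\emph{Case 2: $\mu(A,L)$ is infinitesimal for every deep $A$ and every unlimited $L$.}
By underspill, for each deep $A$ and each standard $\eta>0$, there is a standard $c$ with $\mu(A,c)<\eta$.

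Let $T$ be deep. Let $G(T)$ be the set of tiles reached from $T$ in finitely many steps, each going to a touching tile at an angle $O(\eps)$. These tiles are aligned with $T$, and $G(T)$ is countable by Proposition~\ref{prop:basic}(b). Consider the segments shared by a tile $A\in G(T)$ and a tile $B$ with $\angle(A,B)\gg\eps$. Their orthogonal projections cover a Loeb null subset of the axis of $T$. So some line perpendicular to this axis crosses $T$ and avoids all these segments, as well as all the corners of the patch. Whenever this line leaves a tile of $G(T)$, it enters another one. Hence
\begin{equation}\label{eq:G}
\text{infinitely many tiles of $G(T)$ are at distance at most $1$ from $T$.}
\end{equation}

Let $L=\lfloor\sqrt{N/2}\rfloor$. Let $\cB(r)$ be the set of tiles reached from the central tile in at most $r$ steps, each going to a touching tile at an angle at most $L\eps$. The tiles of $\cB(L^2)$ are deep, and lie in a rectangle of length $O(L^2)$ and width $O(L^5\eps)$. So $|\cB(L^2)|=O(L^7)$, which is less than $2^L$. For some $j<L$, the sets $F=\cB(jL)$ and $F^+=\cB(jL+L)$ therefore satisfy $|F^+|\le2|F|$. Note that $G(T)\subseteq F^+$ for $T\in F$.

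We show that $F$ is $1$-rich. Suppose that an internal $U\subseteq F$ of positive measure contains no $1$-stack. Then each $T\in U$ is aligned with only finitely many tiles of $U$ at distance at most $3$ from $T$. This number is at most a standard $\kappa$ for all $T$ in some internal $U'\subseteq U$ of positive measure.

Say that $(T,X)\in U'\times F^+$ is a $c$-pair if $X$ is at distance at most $1$ from $T$ and lies within $c\eps$ of the line of the axis of $T$. Fix a standard $m$. By (\ref{eq:G}), the least integer $c\ge1$ for which a given $T\in U'$ is in at least $m$ $c$-pairs is standard. It is an internal function of $T$, so it has a standard maximum $c_m$. On the other hand, the tiles forming a $c_m$-pair with a given $X$ are aligned and at mutual distance at most $3$, so there are at most $\kappa$ of them. Thus $m|U'|\le\kappa|F^+|\le2\kappa|F|$ for every standard $m$, a contradiction.
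\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rich}]
Start from the $d$ of Proposition~\ref{prop:start}. As long as there is a heavy $\psi$ with $d\gg\eps/\psi$ for which an $(\eps/\psi)$-rich set exists, replace $d$ by $\eps/\psi$. The successive heavy slopes grow by unlimited factors, so this stops after finitely many steps. The final $d$ satisfies (a).

For (b), the $B_i$ are distinct and deep, and we only have to show that $B_i$ is aligned with $B_0$. Take $p\in A_0\cap B_0$ as the center, and let $p'=g_i(p)$. Choose $t\in A_0$ and $t'\in B_0$ at distance at least $1/2$ from $p$. Let $a,b$ be the exits on the segments from $p$ to $t,t'$, and $a',b'$ those on the segments from $p'$ to $g_i(t),g_i(t')$. Since $A_0$ and $A_i$ are aligned, $|a-a'|=O(\eps)$. The angle between $b-p$ and $b'-p'$ is the rotation angle of $g_i$.

If $B_i$ is not aligned with $B_0$, then $|b-b'|\gg\eps$. Proposition~\ref{prop:gap} gives a heavy $\psi$ and an $(\eps/\psi)$-rich set, with $|p-p'|\gg\eps/\psi$. As $|p-p'|=O(d)$, this contradicts the choice of $d$.
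\end{proof}

\section{Finding a tame component}\label{sec:tame}

In this section, $d$ is given by Lemma~\ref{lem:rich}, $F$ is a $d$-rich set with its Loeb measure, and \emph{stack} means $d$-stack.

\paragraph{Two obstructions.}
We first show that certain crowded configurations cannot be repeated along a stack. Both arguments are in the spirit of Moore's theorem on disjoint triods in the plane \cite{Moore}.

\begin{proposition}\label{prop:bend}
Let $(A_i)$ and $(B_i)$ be stacks with the same motions $g_i$. Suppose that $\angle(A_0,B_0)\gg\eps$, and that $A_0$ and $B_0$ share a segment containing the center $o$. Then, for some $j$, only finitely many tiles meet $A_j\cap\cD$.
\end{proposition}
\begin{proof}
Take $p$ in the relative interior of the shared segment, within $10^{-3}$ of $o$. Take $t$ interior to $A_0$ and $t'$ interior to $B_0$, both at distance at least $0.49$ from $p$. For $i\in\{0,1,2\}$, let $p_i=g_i(p)\in\cD$, and let $a_i,b_i$ be the exits on the segments from $p_i$ to $g_i(t),g_i(t')$.

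The $a_i$ are three distinct points of one place. The $b_i$ also lie in one place, which is a different one because $\angle(A_0,B_0)\gg\eps$. For the same reason, the six tiles are distinct. The broken line $a_ip_ib_i$ lies in the interior of $A_i\cup B_i$, so it meets no other tile.

Let $a_j$ be the one of the $a_i$ which is between the two others, and form the fence of the two other indices. The points inside $\cC$ near $a_j$ are enclosed. The part of $A_j$ inside $\cC$ is convex and misses the fence, so it is enclosed. By Proposition~\ref{prop:fence}, every tile meeting $A_j\cap\cD$, apart from the four tiles of the fence, has an exit on one of two arcs of length $O(\eps)$. There are finitely many such tiles.
\end{proof}

\begin{proposition}\label{prop:fan}
Let $(A_i)$ be a stack with motions $g_i$, and let $o\in A_0$. If each point $g_i(o)$ belongs to infinitely many tiles aligned with $A_0$, then $g_i(o)$ takes at most four values.
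\end{proposition}
\begin{proof}
Take $o$ as the center, and choose one exit in the interior of each of these tiles. The chosen exits lie in the two places where the line of the axis of $A_0$ meets $\cC$. Each place is ordered along $\cC$, and only finitely many chosen exits lie between any two of its points. So, for each $i$, the exits of the tiles containing $g_i(o)$ are unbounded in one of the two directions of one of the two places.

If there are five values, two of them, $v\ne v'$, have the same place and direction. We then find exits $c_1,c_2,c_3,c_4$ of four distinct tiles, in this order on $\cC$, such that the first and third tiles contain $v$, and the two others contain $v'$. The broken lines $c_1vc_3$ and $c_2v'c_4$ must meet. But, apart from $v$ and $v'$, their four segments lie in the interiors of distinct tiles, while $v$ and $v'$ are interior to no tile. This is a contradiction.
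\end{proof}

\paragraph{The number of sides.}
Call a corner \emph{sharp} if its angle is at most $2\pi/3$. Since the exterior angles add up to $2\pi$, the polygon $P$ has at most six sharp corners.

\begin{proposition}\label{prop:n}
The number $n$ is finite.
\end{proposition}
\begin{proof}
Otherwise, there is an internal set $V$ of non-sharp corners of $P$, with unlimited cardinality and diameter at most $10^{-3}$. Let $T\in F$ and $v\in V$. At $h_T(v)$, the other tiles fill an angle strictly between $\pi$ and $4\pi/3$. So the two tiles next to $T$ around this point are distinct, and one of them, say $B(T,v)$, has a sharp corner there. It shares with $T$ a segment ending at $h_T(v)$. We make this choice internally. For a given $v$, the isometry $h_T^{-1}h_{B(T,v)}$ takes at most $24$ values. For a given $T$, a tile is equal to $B(T,v)$ for at most six corners $v$.

Let $L=\sqrt{|V|}$. By Proposition~\ref{prop:basic}(b), for each $T$, only $O(L)$ corners $v\in V$ satisfy $\angle(T,B(T,v))\le L\eps$. By averaging, there is a $v$ such that this angle exceeds $L\eps$ for at least half of the $T\in F$. Among these tiles, a set of positive measure has a common value of $h_T^{-1}h_{B(T,v)}$. Take a stack $(A_i)$ in this set. By Lemma~\ref{lem:rich}(b), the tiles $B(A_i,v)$ form a stack with the same motions.

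Take $h_{A_0}(v)$ as the center. For every $j$ we have $h_{A_j}(V)\subseteq\cD$, so the infinitely many tiles $B(A_j,v')$, $v'\in V$, meet $A_j\cap\cD$. This contradicts Proposition~\ref{prop:bend}.
\end{proof}

\paragraph{Addresses.}
The relative position of two linked tiles is determined by the labels of the two ends and by the kind of the link. An \emph{address} is a finite sequence of such data. Since $n$ is finite, there are countably many addresses. The set of the $T\in F$ from which an address $u$ can be followed is internal. We denote by $Tu$ the tile which is reached. The isometry $h_T^{-1}h_{Tu}$ depends only on $u$.

If $u$ can be followed from all the tiles of a stack $(T_i)$, then $(T_iu)$ is a stack with the same motions. This follows from Lemma~\ref{lem:rich}(b), by induction on the length of $u$.

\begin{lemma}\label{lem:tame}
For almost every $T\in F$, the component $\Gamma(T)$ is tame.
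\end{lemma}
\begin{proof}
Let $\cE$ be a finite cover of $P$ by internal subsets of diameter at most $10^{-3}$. We define two exceptional subsets of $F$.
\begin{itemize}
\item $T\in Z_1$ if there are $E\in\cE$ and $A,B\in\Gamma(T)$ with $\angle(A,B)\gg\eps$, such that $A$ and $B$ share a segment which meets $h_A(E)$, and infinitely many tiles meet $h_A(E)$.
\item $T\in Z_2$ if there are $A,A'\in\Gamma(T)$, a corner $v$ of $A$ and a corner $v'\ne v$ of $A'$, such that $v$ belongs to infinitely many tiles aligned with $A$, and $v'$ belongs to infinitely many tiles aligned with $A'$.
\end{itemize}
Both sets are countable unions of pieces on which the two addresses, and $E$ or the labels of the two corners, are fixed. The pieces are obtained from internal sets by countable unions and intersections, so they are measurable.

Suppose that a piece of $Z_1$ has positive measure. It contains a stack, and the two addresses give stacks $(A_i)$ and $(B_i)$ with the same motions. Take the center in $h_{A_0}(E)\cap B_0$. Then $h_{A_j}(E)\subseteq A_j\cap\cD$ for every $j$, which contradicts Proposition~\ref{prop:bend}.

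Suppose that a piece of $Z_2$ has positive measure. We get stacks $(A_i)$ and $(A'_i)$ with the same motions $g_i$, and corners $v\ne v'$ of $A_0$ and $A'_0$. By Proposition~\ref{prop:fan}, the pair $(g_i(v),g_i(v'))$ takes at most $16$ values. But this pair determines the orientation-preserving isometry $g_i$, and the $g_i$ are distinct. So $Z_1$ and $Z_2$ are null.

Let $T\in F\setminus(Z_1\cup Z_2)$. Suppose that some $A\in\Gamma(T)$ shares a segment with infinitely many $B\in\Gamma(T)$. As $n$ is finite, $\angle(A,B)$ takes finitely many values, so one value occurs infinitely often. It is $\gg\eps$ by Proposition~\ref{prop:basic}(b). Infinitely many of the corresponding tiles meet the same set $h_A(E)$. So $T\in Z_1$, a contradiction. This proves (T1).

Let $v$ be a cusp of $\Gamma(T)$, and let $A\in\Gamma(T)$ have a corner at $v$. Following the folded links around $v$ from $A$, in at least one of the two directions, gives an infinite sequence of distinct tiles of $\Gamma(T)$. Consecutive tiles share a segment containing $v$. Since $T\notin Z_1$, they make an angle $O(\eps)$. So all these tiles are aligned with $A$. Since $T\notin Z_2$, there cannot be two cusps. This proves (T2).
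\end{proof}

\paragraph{Results.}
By Proposition~\ref{prop:n} and Lemma~\ref{lem:tame}, the hypotheses of Lemma~\ref{lem:real} hold. So some $P_k$ tiles the plane, contrary to its choice. This completes the proof of Theorem~\ref{th:main}.

We now combine it with the classification. A convex pentagon tiles the plane if and only if it belongs to one of the Types 1 to 15 of \cite{Rao}. A convex hexagon tiles the plane if and only if it belongs to one of the three families of \cite{Reinhardt}. No convex polygon with seven or more sides tiles the plane \cite{Niven}. The first of these results is computer-assisted, and only the following corollary depends on it.

\begin{corollary}\label{cor:main}
A convex pentagon can be surrounded $N_0$ times if and only if it belongs to one of the 15 known families. The only other convex bodies which can be surrounded $N_0$ times are the triangles, the quadrilaterals and the hexagons of Reinhardt's three families.
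\end{corollary}

In particular, Mann's conjecture holds with the bound $1$ replaced by an absolute constant. Heesch's pentagon shows that $N_0\ge2$. The least possible value of $N_0$, and Mann's conjecture itself, remain open.

\end{document}
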